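\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{\sc Theorem}[section]
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{corollary}[theorem]{\sc Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{\sc Definition}
\newtheorem{remark}{\sc Remark}
\def\div{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\p{\partial}
\def\D{\mathcal D}
\def\N{\mathcal N}
\def\M{\mathcal M}
\def\R{\mathcal R}
\def\T{\mathcal T}
\def\A{\mathsf A}
\def\pp{\mathsf p}
\def\qq{\mathsf q}
\def\ve{\varepsilon}

\title[The splash threshold for vortex sheets]{On the curvature threshold for splash singularities of vortex sheets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

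\begin{abstract}
Coutand and Shkoller proved that a planar vortex sheet with surface tension cannot self-intersect as long as its curvature $H$ and the velocity of one fluid are bounded in $W^{2,\infty}$ and the sheet stays away from the wall. We remove the hypotheses on the velocity and on the wall, and we allow $H_{ss}$ to blow up. If $H$ is bounded in $C^\alpha$ for some $0<\alpha<2$, and
$\limsup_{t\to T}\sigma(T-t)^2\|H_{ss}\|_{L^\infty}<m(m+1)\min\rho^\pm$ with $m=4/(2-\alpha)$,
then the sheet touches neither itself nor the wall at time $T$. The constant is optimal whenever $m$ is a large even integer.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The splash singularity for two fluids}
An interface forms a \emph{splash} if it touches itself in finite time while its short arcs remain regular, and a \emph{splat} if the contact takes place along an arc. Both occur for one fluid bounded by vacuum \cite{CCFGG,CS14}. A second fluid would have to be expelled from the closing gap, and Fefferman, Ionescu, \& Lie \cite{FIL} and Coutand \& Shkoller \cite{CS} showed that this cannot be done smoothly.

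The theorem of \cite{CS} has three hypotheses: the curvature is bounded in $W^{2,\infty}$, the velocity of one fluid is bounded in $W^{2,\infty}$ along the interface, and the interface keeps a fixed distance from the wall. Only the first expresses the regularity of the interface. We show that the other two are unnecessary, and we relax the first to an explicit blow-up rate.

\subsection{The two-fluid Euler equations}
Let $\D$ be a bounded planar domain of class $C^{2,1/2}$, or the periodic channel $(\mathbb R/2\mathbb Z)\times(-2,2)$. It is filled by two fluids of densities $\rho^\pm>0$, which occupy open sets $\Omega^\pm(t)$. Their common boundary $\Gamma(t)\subset\D$ is a finite union of disjoint simple closed curves. With surface tension $\sigma>0$ and gravity $g$, the equations are
\begin{subequations}\label{euler}
\begin{alignat}{2}
\rho^\pm(u^\pm_t+u^\pm\cdot\nabla u^\pm)+\nabla p^\pm&=-\rho^\pm g\,\mathrm e_2&&\qquad\text{in }\Omega^\pm(t),\\
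\operatorname{curl}u^\pm=\div u^\pm&=0&&\qquad\text{in }\Omega^\pm(t),\\
p^+-p^-=\sigma H,\qquad u^\pm\cdot n&=V&&\qquad\text{on }\Gamma(t),\\
u^\pm\cdot n&=0&&\qquad\text{on }\p\D .
\end{alignat}
\end{subequations}
Here $n$ is the unit normal, which on $\Gamma$ points into $\Omega^-$, and $V$ is the normal speed of $\Gamma$.

\subsection{Outline of the paper}
Section \ref{sec_geom} fixes the notation, Section \ref{sec_main} states the results, and Section \ref{sec_evol} collects the evolution equations on the interface. In Section \ref{sec_ell} we estimate $\nabla u$ and $\nabla p$ with constants that do not depend on the width of the gaps.

Section \ref{sec_vel} shows that the curvature controls the velocity, for two reasons. A curve that remains regular cannot sustain a rough normal velocity. Particles on the curve cannot overtake one another, forward or backward in time, and this bounds the oscillation of the tangential velocity.

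In Section \ref{sec_proof} we follow a short material arc on the outermost sheet through a supposed contact point. The fluid it carries does not fit into the final cusp, which proves the main theorem. In Section \ref{sec_opt} we construct solutions for which the constant is attained.

\subsection{Prior results}

\subsubsection{Existence and breakdown}
For local well-posedness of vortex sheets with surface tension, see Ambrose \cite{Am} and Cheng, Coutand, \& Shkoller \cite{CCS}. Pinching was observed numerically by Hou, Lowengrub, \& Shelley \cite{HLS}, and by Pugh \& Shelley \cite{PS} in thin-jet models. Coutand \cite{Co} proved finite-time breakdown for a heavy drop, with blow-up of a norm that involves both the velocity and the interface. C\'ordoba, Enciso, \& Grubic \cite{CEG} constructed stationary self-intersecting interfaces.

\subsubsection{Absence of splash singularities}
In \cite{FIL} the interface is assumed bounded in $C^4$, and one velocity trace in $C^3$, jointly in space and time. Bulut \cite{Bu} and Hao \cite{Ha} treated an Euler fluid coupled to a viscous or a conducting fluid, again under bounds on the velocity. For SQG fronts and the Muskat problem, where the curve determines the velocity, see Gancedo \& Strain \cite{GS}.

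\subsubsection{Ideas taken from earlier work}
The Burgers structure of the equation for the sheet strength is used in \cite{FIL,CS}, and our inequality \eqref{riccati} is a two-particle version of the Riccati equation of \cite{CS}. Lemma \ref{layers} is a form of the estimate of Li \& Vogelius \cite{LV}, proved along the lines of Dong \cite{Do}. The choice of time in Theorem \ref{velocity} is a doubling argument, as in \cite{PQS}. Solving backward from the time of contact goes back to \cite{CCFGG,CS14}. We use the Schauder and De Giorgi--Nash estimates \cite{GT} freely.

\section{The local geometry of the interface}\label{sec_geom}

We treat the wall as a motionless part of the interface and set $\Sigma(t)=\Gamma(t)\cup\p\D$. Arc length is $s$, the unit tangent is $\tau$, and $\tau_s=-Hn$. We write $[F]=F^+-F^-$, and omit $\pm$ in statements that hold for both fluids. H\"older norms on $\Sigma$ are taken along each component with respect to $s$, and include the traces from both sides. We write $C^{k+\gamma}$ for $C^{k,\gamma}$, and $Q_r=(-r,r)^2$.

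\begin{definition}\label{def_sol}
A \emph{solution on $[0,T)$} is a classical solution of \eqref{euler} with the following properties on each interval $[0,T']$, $T'<T$: $\Gamma(t)$ is embedded and bounded in $W^{4,\infty}$, $u^\pm$ is $C^1$ in $(x,t)$ up to the boundary, and $\nabla u^\pm(t)$ is bounded in $C^{1/2}$. There is \emph{no contact at time $T$} if, for some $c>0$,
\[
|X-Y|\ge c\min\{1,d_{\Sigma(t)}(X,Y)\}\qquad\text{for all }X,Y\in\Sigma(t),\ t<T .
\]
Here $d_\Sigma$ is the distance along $\Sigma$, which is infinite between different components.
\end{definition}

Nothing is assumed to be uniform as $T'\to T$. By Sobolev embedding and Schauder theory for the pressure, the class includes the solutions of \cite{CS}, which have $u^\pm\in H^3$. Conservation of energy gives
\begin{equation}\label{energy}
\|u(t)\|_{L^2(\D)}+|\Gamma(t)|\lesssim1 .
\end{equation}

\begin{lemma}\label{sheets}
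Let the curvature of $\Sigma(t)$ be bounded in $C^{\alpha_0}$, $0<\alpha_0<1$. There is $r_0>0$ with the following property. In coordinates centered at any $X\in\Sigma(t)$, with the first axis tangent to $\Sigma(t)$, the set $\Sigma(t)\cap Q_{r_0}$ is covered by a bounded number of graphs $f_1<\dots<f_N$ over $(-r_0,r_0)$. These \emph{sheets} are contained in $\Sigma(t)$, and
\begin{equation}\label{slopes}
|f_i'|\le\tfrac12,\qquad\|f_i\|_{C^{2+\alpha_0}}\lesssim1,\qquad|f_i'-f_j'|\lesssim|f_i-f_j|^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Arcs of a fixed small length are almost straight. If $r_0$ is much smaller than this length, an arc that enters $Q_{r_0}$ must be almost horizontal, since otherwise it would cross the arc through $X$. It therefore extends to a graph over $(-2r_0,2r_0)$. Distinct graphs are disjoint, and \eqref{energy} bounds their number. The last inequality is Taylor's formula for a positive function with bounded second derivative.
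\end{proof}

We shall also use real interpolation of H\"older spaces on an interval. Let $0\le s_0<s_1$, with $s=(s_0+s_1)/2\notin\mathbb Z$. If for every $\ve>0$ we can write $F=F_0+F_1$ with $\|F_0\|_{C^{s_0}}\le\ve A$ and $\|F_1\|_{C^{s_1}}\le B/\ve$, then
\begin{equation}\label{interp}
\|F\|_{C^s}\lesssim\sqrt{AB}.
\end{equation}
For integer $s_i$, the space $C^{s_i}$ may be replaced by $W^{s_i,\infty}$.

\section{The main result}\label{sec_main}

\begin{theorem}[No contact below the threshold]\label{thm1}
Let $0<\alpha<2$ and $m=4/(2-\alpha)$. Suppose that a solution on $[0,T)$ satisfies
\begin{gather}
\sup_{t<T}\|H\|_{C^\alpha(\Gamma(t))}<\infty,\label{H1}\\
\limsup_{t\to T}\,(T-t)^2\|H_{ss}\|_{L^\infty(\Gamma(t))}<m(m+1)\,\frac{\min\{\rho^+,\rho^-\}}{\sigma}.\label{H2}
\end{gather}
Then $u^\pm$ are bounded on $[0,T)$, and there is no contact at time $T$.
\end{theorem}

\begin{corollary}
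If $H$ is bounded in $W^{2,\infty}(\Gamma(t))$ for $t<T$, then there is no splash, no splat, and no contact with the wall at time $T$.
\end{corollary}

\begin{theorem}[The constant is attained]\label{thm2}
Let $\D$ be the periodic channel and $g=0$. For every sufficiently large even integer $m$, there is a solution on some $[0,T)$ whose interface is a single closed curve that touches itself at time $T$, such that \eqref{H1} holds with $\alpha=2-4/m$ and the two sides of \eqref{H2} are equal.
\end{theorem}

\begin{remark}
The Corollary is the theorem of \cite{CS} without its hypotheses on $u^+$ and on the wall. Without a bound on $u^+$, either fluid may form the thin layer, and several layers may collapse at the same point. Theorem \ref{thm1} covers these cases. Its constant satisfies $m(m+1)>6$ for every $\alpha$.
\end{remark}

\begin{remark}
The constant has a simple formal explanation. If the gap has width $(T-t)^m+x^2$, the fluid at its center is stretched by the factor $J=(T-t)^{-m}$. This requires $\sigma H_{ss}=\rho\ddot J/J=\rho\,m(m+1)(T-t)^{-2}$. The curvature then varies by $(T-t)^{m-2}$ over the length $(T-t)^{m/2}$, which is the scaling of $C^\alpha$. We prove optimality only for the values of $m$ in Theorem \ref{thm2}, and we do not treat $\alpha=0$.
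\end{remark}

Until the end of Section \ref{sec_proof} we assume \eqref{H1} and \eqref{H2}. Constants may depend on the solution, but not on $t$. We set
\[
\mu=(T-t)^{-1},\qquad\omega=2/m=1-\alpha/2,\qquad\alpha_0=\min\{\alpha,\tfrac12\}.
\]
Let $\beta_1>0$ be the De Giorgi--Nash exponent for the equations $\div(k\nabla\phi)=0$ in which $k$ or $1/k$ takes the values $\rho^\pm$. We fix $0<\beta<\min\{\alpha_0/2,\,1/8,\,\beta_1\}$. Interpolation between \eqref{H1} and \eqref{H2} gives, for some $\kappa_0\in[\frac25,\frac12)$,
\begin{equation}\label{Hint}
\|H\|_{C^{2-\omega}(\Gamma)}\lesssim\mu,\qquad\|H\|_{C^{1+\beta}(\Gamma)}\lesssim\mu^{2\kappa_0}.
\end{equation}

\section{Evolution equations on the interface}\label{sec_evol}

Let $D_t=\p_t+u\cdot\nabla$ and $P=p+\rho gx_2$, so that $\rho D_tu=-\nabla P$. On $\Sigma$ we write $u=a\tau+Vn$. Since $u_s=(a_s+HV)\tau+(V_s-Ha)n$,
\begin{equation}\label{Dta}
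D_t\tau=(V_s-Ha)n,\qquad D_ta=-\rho^{-1}P_s+V(V_s-Ha).
\end{equation}
By Kelvin's theorem, $\oint a\,ds$ is constant in time on each component of $\Sigma$. Let $I(t)\subset\Sigma(t)$ be an arc transported by one of the fluids, let $\ell$ be its length, and let $\delta F$ denote the increment of $F$ along it. Then
\begin{equation}\label{length}
\dot\ell=\delta a+\int_IHV\,ds .
\end{equation}
On a moving sheet $x_2=f(x_1,t)$, two applications of $D_t$ give
\begin{equation}\label{ftt}
f_t=u_2-u_1f',\qquad f_{tt}=D_tu_2-f'D_tu_1-2u_1f_t'-u_1^2f''.
\end{equation}

Finally, set $\xi=\rho^-a^--\rho^+a^+$ on $\Gamma$. We subtract the equations \eqref{Dta} for the two fluids and use $D_t^+=D_t^-+(a^+-a^-)\p_s$. This gives
\begin{equation}\label{xi}
\begin{gathered}
D_t^-\xi=\sigma H_s+c_0+c_1\xi,\\
c_0=(\rho^--\rho^+)\Big(VV_s+\frac{\rho^+}{\rho^-}a^+a^+_s-g\tau_2\Big),\qquad c_1=-HV-\frac{\rho^+}{\rho^-}a^+_s .
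\end{gathered}
\end{equation}
For an arc transported by $u^-$, equation \eqref{length} becomes
\begin{equation}\label{length2}
\dot\ell=\frac{\delta\xi}{\rho^-}-\int_Ic_1\,ds .
\end{equation}

\section{Bounds for $\nabla u$ and $\nabla p$ that are uniform in the gap}\label{sec_ell}

In this section time is fixed. We measure the velocity by
\[
\N=1+\|a\|_{C^\beta(\Sigma)}+\|V\|_{C^{1+\beta}(\Sigma)}.
\]
The maximum principle gives $|u|\lesssim\N$ in $\D$. Locally we write $u=(\p_2\Psi,-\p_1\Psi)$. The trace $\psi(x_1)$ of $\Psi$ on a sheet $f$ satisfies $\psi'=-f_t$, so that $\|\psi'\|_{C^{1+\beta}}\lesssim\N$.

\begin{lemma}\label{film}
There is $h_*>0$ with the following property. Suppose that a segment of length $h\le h_*$ leaves $\Sigma$ along the normal, runs through one fluid, and ends on $\Sigma$. Then, on this segment,
\begin{equation}\label{film1}
\operatorname{osc}\nabla u\lesssim\N,\qquad|\nabla u|\lesssim\N h^{(\beta-1)/2}.
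\end{equation}
Moreover, $|\nabla u|\lesssim\N\dist(\cdot,\Sigma)^{(\beta-1)/2}$ in $\D\setminus\Sigma$.
\end{lemma}

\begin{proof}
\emph{Step 1. Comparison with a harmonic polynomial.} Let the segment be $\{0\}\times[0,h]$, joining the consecutive sheets $f_0<f_1$, with $f_0(0)=f_0'(0)=0$. Put $R=c\sqrt h$ with $c$ small, and take $h_*\le c^2$. By \eqref{slopes}, for $|x_1|\le R$ we have $|f_i'|\lesssim R$ and $h/2\le f_1-f_0\le2h$. Let $\psi_i$ be the traces of $\Psi$, and set
\[
q=\psi_1-\psi_0=\int_{f_0}^{f_1}u_1\,dx_2,\qquad\bar u=\frac q{f_1-f_0}.
\]
From $|q|\lesssim\N R^2$ and $|q''|\lesssim\N$ we obtain $|q'|\lesssim\N R$, and hence $|\bar u'|\lesssim\N/R$. Consider the harmonic polynomial
\[
\Pi=\psi_0(0)+\psi_0'(0)x_1+\big(\bar u(0)+\bar u'(0)x_1\big)x_2 .
\]
Both traces of $\Psi-\Pi$ vanish to second order at $x_1=0$. Their second derivatives are $O(\N)$, with $C^\beta$ seminorm $O(\N h^{-\beta})$ for $|x_1|\le h$. Since also $|\p_2(\Psi-\Pi)|\lesssim\N$, we have $|\Psi-\Pi|\lesssim\N x_1^2$ on the whole boundary of $\{|x_1|<R,\ f_0<x_2<f_1\}$.

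Comparison with $C\N(x_1^2-x_2^2+Ch^2)$ gives $|\Psi-\Pi|\lesssim\N h^2$ for $|x_1|\le h$. The Schauder estimate at scale $h$ now shows that, on the segment,
\begin{equation}\label{film2}
|\nabla^2\Psi-\nabla^2\Pi|\lesssim\N .
\end{equation}
The matrix $\nabla^2\Pi$ is constant and of size $|\bar u'(0)|$. This proves the first bound in \eqref{film1}, and $|\nabla u|\lesssim\N h^{-1/2}$.

\emph{Step 2. Arbitrary points.} Let $Y\in\D$, and let $X$ be a nearest point of $\Sigma$. If $|Y-X|\ge h_*/2$, interior estimates give $|\nabla u(Y)|\lesssim\N$. Otherwise, follow the normal from $X$ through $Y$. If it does not meet $\Sigma$ within the distance $h_*$, then by \eqref{slopes} no other sheet on that side comes within a fixed distance of $[X,Y]$, and the Schauder estimate again gives $|\nabla u(Y)|\lesssim\N$. If it does, Step 1 applies with $h\ge|Y-X|$. Thus $|\nabla u|\lesssim\N\dist(\cdot,\Sigma)^{-1/2}$.

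\emph{Step 3. Improving the exponent.} We return to Step 1 and integrate the last bound vertically. This gives $|\bar u-u_1(x_1,f_0)|\lesssim\N\sqrt h$, so that $|\bar u-\bar u(0)|\lesssim\N R^\beta$ for $|x_1|\le R$. The function $\tilde q=q-\bar u(0)(f_1-f_0)$ therefore satisfies $|\tilde q|\lesssim\N R^{2+\beta}$ and $\|\tilde q''\|_{C^\beta}\lesssim\N$. By interpolation, $h|\bar u'(0)|=|\tilde q'(0)|\lesssim\N R^{1+\beta}$. Together with \eqref{film2} and Step 2, this proves the remaining assertions.
\end{proof}

In the next two statements, $\nabla P$ and $\Delta P$ are computed in each fluid separately.

\begin{lemma}\label{layers}
Let $P$ be any function that is $C^1$ up to the boundary in each fluid, with $|\Delta P|\le B\dist(\cdot,\Sigma)^{\beta-1}$ and
\[
\|[P]\|_{C^{1+\beta}(\Gamma)}+\|[\rho^{-1}\p_nP]\|_{C^\beta(\Gamma)}+\|\p_nP\|_{C^\beta(\p\D)}+\|\nabla P\|_{L^2(\D)}\le B .
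\]
Then $\|\nabla P\|_{C^\beta(\Sigma)}\lesssim B$.
\end{lemma}

\begin{proof}
\emph{Step 1. Reductions.} By Lemma \ref{sheets}, the integral of $|\Delta P|$ over any disc of radius $r$ is $O(Br^{1+\beta})$. The Newtonian potential of $\Delta P$ therefore has $C^{1+\beta}$ norm $O(B)$. After subtracting it, we may assume that $\Delta P=0$. Then $S=\sup|\nabla P|$ is attained on $\Sigma$.

Near the wall, we straighten $\p\D$ by a local conformal map, which is $C^{2,1/2}$ by the Kellogg--Warschawski theorem, and reflect $P$ and $\rho$ evenly. The wall becomes one more sheet, with jumps of the same regularity. Hence it suffices to work in the configuration of Lemma \ref{sheets} at a point $X=0$, with fluid on both sides of every sheet.

\emph{Step 2. Freezing the layers.} Let $k=1/\rho$ and $E=\nabla P$. Put $\chi_i=1_{\{x_2>f_i\}}$ if $f_i(0)\ge0$, and $\chi_i=-1_{\{x_2<f_i\}}$ otherwise. With normals and jumps taken upward, and regarded as functions of $x_1$, define
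\[
G=\sum_i\Big([P]_i',\ [k\p_nP]_i\sqrt{1+f_i'^2}\Big)\chi_i .
\]
In the sense of distributions, $\p_1E_2=\p_2(E_1-G_1)$ and $\p_1(kE_1)+\p_2(kE_2-G_2)=0$.

Let $\bar k=k(0,x_2)$ and $\bar G=G(0,x_2)$. The sheets that meet $Q_r$ have slope $O(r^{1/2})$ there. Outside a subset of $Q_r$ of relative area $O(r^{1/2})$, we thus have $k=\bar k$ and $|G-\bar G|\lesssim Br^\beta$. Set
\[
U=(E_1,\bar kE_2)-\bar G,\qquad W=(U_1,U_2/\bar k).
\]
Because $\bar k$ and $\bar G$ do not depend on $x_1$, we have $\operatorname{curl}W=\operatorname{curl}F$ and $\div(\bar kW)=\div\tilde F$, where
\[
F=(G_1-\bar G_1,0),\qquad\tilde F=(\bar k-k)E+(0,G_2-\bar G_2).
\]
The root mean squares of $F$ and $\tilde F$ on $Q_r$ are $O(Br^\beta+Sr^{1/4})$.

\emph{Step 3. Decay of the oscillation.} Write $W=F+\nabla\phi$, and let $\phi_0$ solve $\div(\bar k\nabla\phi_0)=0$ in $Q_r$ with the boundary values of $\phi$. By the energy estimate, $W-\nabla\phi_0$ obeys the same bound as $F$ and $\tilde F$. Difference quotients in $x_1$ show that $\p_1\phi_0$ is an $H^1_{\rm loc}$ solution of the equation for $\phi_0$. Its conjugate $\bar k\p_2\phi_0$ solves the equation with coefficient $1/\bar k$. We apply the De Giorgi--Nash estimate to both. If $\mathcal O(r)$ is the root mean square oscillation of $U$ on $Q_r$, we find that
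\[
\mathcal O(\theta r)\lesssim\theta^{\beta_1}\mathcal O(r)+\theta^{-1}(Br^\beta+Sr^{1/4}),\qquad0<\theta<1 .
\]
Iteration with a fixed small $\theta$ gives
\begin{equation}\label{camp}
\mathcal O(r)\lesssim(r/R)^\beta\big(B/R+SR^{1/4}\big),\qquad0<r\le R\le r_0 .
\end{equation}
As $r\to0$, the mean of $U$ on $Q_r$ tends to the lower trace of $(P_s,k\p_nP)$ at $X$. Summing \eqref{camp} over dyadic $r$, we obtain $S\lesssim B/R+SR^{1/4}$. A fixed small $R$ yields $S\lesssim B$.

Finally, let $X'$ lie on the same sheet at distance $r$ from $X$. The functions $U$ associated with $X$ and $X'$ differ by $O(Br^\beta)$ in root mean square on $Q_{4r}$. With \eqref{camp}, this gives the H\"older bound for the lower traces. The jump conditions give it for the upper traces.
\end{proof}

\begin{proposition}\label{pressure}
The pressure satisfies $\|\nabla P\|_{C^\beta(\Sigma)}\lesssim\N^2+\|H\|_{C^{1+\beta}(\Gamma)}$. There is $c>0$ such that, if $\N+\|H\|_{C^{1+\beta}(\Gamma)}\le\Theta$, then $\|P_s\|_{L^\infty(\Sigma)}\lesssim\Theta^{2-c}$.
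\end{proposition}

\begin{proof}
In each fluid $-\Delta P=\rho|\nabla u|^2$, which is controlled by Lemma \ref{film}. We have $[P]=\sigma H+[\rho]gx_2$. By \eqref{ftt}, the functions $[\rho^{-1}\p_nP]$ on $\Gamma$ and $\p_nP$ on $\p\D$ have $C^\beta$ norm $O(\N^2)$. To apply Lemma \ref{layers}, it remains to estimate $\nabla P$ in $L^2$.

Extend $u$ and $D_tu$ by zero outside $\D$, and let $\nu=\div D_tu$. The bounds just listed show that $\nu$ is a measure whose variation on any disc of radius $r$ is $O(\N^2r)$. Differentiating $\int u\cdot\nabla\varphi=0$ along the flow shows that also $\nu=\p_i\p_j(u_iu_j)$.

Let $\varphi\in H^1$ be continuous, with mollifications $\varphi_\ve$. By \eqref{energy}, $|\langle\nu,\varphi_\ve\rangle|\lesssim\ve^{-2}\|\nabla\varphi\|_{L^2}$. Since $|\varphi_\ve-\varphi_{\ve/2}|^2(x)\lesssim\int_{|y-x|<\ve}|\nabla\varphi|^2$, the Cauchy--Schwarz inequality gives
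\[
|\langle\nu,\varphi_\ve-\varphi_{\ve/2}\rangle|\lesssim\N^2\ve^{1/2}\|\nabla\varphi\|_{L^2}.
\]
Summing dyadically from $\ve=\N^{-4/5}$, we obtain
\begin{equation}\label{nu}
\Big|\int_\D\rho^{-1}\nabla P\cdot\nabla\varphi\Big|=|\langle\nu,\varphi\rangle|\lesssim\N^{8/5}\|\nabla\varphi\|_{L^2}.
\end{equation}

Next, split $[P]$ by a partition of unity into pieces $j(x_1)$, each supported on a short graph $f$. Lift each piece to $\pm j(x_1)\chi(x_2)1_{\{x_2>f\}}$, where the cut-off $\chi$ equals $1$ near the graph. The other sheets play no role in this construction. The sum $J$ of the lifts has the same jump as $P$, and $|J|+|\nabla J|\lesssim1+\|H\|_{C^1}$. Thus $P-J\in H^1(\D)$. Using an extension of it in \eqref{nu}, and then the trace theorem on each sheet, we find a constant $\bar P$ with
\[
\|\nabla P\|_{L^2(\D)}+\|P-\bar P\|_{L^2(\Sigma)}\lesssim\N^{8/5}+\|H\|_{C^1(\Gamma)}.
\]
Lemma \ref{layers} now proves the first assertion. For the second, $P-\bar P$ is $O(\Theta^{8/5})$ in $L^2(\Sigma)$ and $O(\Theta^2)$ in $C^{1+\beta}(\Sigma)$, and we interpolate.
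\end{proof}

\section{The curvature controls the velocity}\label{sec_vel}

In exponents, $c$ denotes a fixed small positive number.

\begin{lemma}\label{normal}
If $\N^2+\|H\|_{C^{1+\beta}(\Gamma)}\le\Theta^2$ on $[t_0-1/\Theta,t_0]$, then $\|V(t_0)\|_{C^{1+\beta}}\lesssim\Theta^{1-c}$.
\end{lemma}

\begin{proof}
By \eqref{Dta}, $|u|+|D_t\tau|\lesssim\Theta$. Hence each sheet remains a graph $f$ over a fixed interval for $t_0-c'/\Theta\le t\le t_0$, where $c'>0$ is small. By \eqref{ftt} and Proposition \ref{pressure}, $|f_{tt}|\lesssim\Theta^2$. For $\ve\le c'/\Theta$ we write
\begin{equation}\label{split}
f_t(t_0)=\frac{f(t_0)-f(t_0-\ve)}\ve+\frac1\ve\int_0^\ve(\ve-t)f_{tt}(t_0-t)\,dt .
\end{equation}
The first term is $O(1/\ve)$ in $C^{2+\alpha_0}$, and the second is $O(\ve\Theta^2)$ in $L^\infty$. For larger $\ve$, the function $f_t$ is itself $O(\ve\Theta^2)$. By \eqref{interp}, $\|f_t(t_0)\|_{C^{1+\alpha_0/2}}\lesssim\Theta$.

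On the other hand, $f_t=-\psi'$, and $\psi$ is bounded in $L^2$ modulo constants by \eqref{energy} and the trace theorem. Since $\beta<\alpha_0/2$, interpolation proves the lemma.
\end{proof}

\begin{lemma}\label{tangential}
Let $\N+\|H\|_{C^{1+\beta}(\Gamma)}\le\Theta$ on $[t_0-2d,t_0+d]$, with $\Theta\ge1/d$. Then, at time $t_0$,
\[
\|V\|_{C^{1+\beta}}\lesssim\Theta^{1-c},\qquad|D_ta|\lesssim\Theta^{2-2c},\qquad\|a\|_{C^{1/2}}\lesssim\Theta^{1-c}+1/d .
\]
\end{lemma}

\begin{proof}
After decreasing $c$, the first two bounds hold for $|t-t_0|\le d$ by Lemma \ref{normal}, Proposition \ref{pressure}, and \eqref{Dta}. By \eqref{length}, every material arc then satisfies
\[
|\dot\ell-\delta a|\lesssim\Theta^{1-c}\ell,\qquad\Big|\frac{d}{dt}\delta a\Big|\le B:=C\Theta^{2-2c}.
\]
Let $\ve\le\ve_1:=\min\{d,\Theta^{c-1}\}$. If $|\delta a(t_0)|>2B\ve$, then $\delta a$ keeps its sign and at least half of its size for $|t-t_0|\le\ve$. Since $\ell$ is positive at both times $t_0\pm\ve$, this forces $\ve|\delta a(t_0)|\lesssim\ell(t_0)$. In either case,
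\[
|\delta a(t_0)|\lesssim\ell(t_0)/\ve+B\ve .
\]
The choice $\ve=\ve_1\min\{1,\ell(t_0)^{1/2}\}$ bounds the $C^{1/2}$ seminorm of $a$. The components of $\Sigma$ have length bounded below, because their curvature is bounded. Kelvin's theorem therefore bounds the mean of $a$ on each of them.
\end{proof}

\begin{theorem}\label{velocity}
On $[0,T)$ we have $\|u\|_{L^\infty}\lesssim1$, $\ \N\lesssim\mu^{1/2}$, and $\|\nabla P\|_{C^\beta(\Sigma)}\lesssim\mu$.
\end{theorem}

\begin{proof}
\emph{Step 1. The bound $\N\lesssim\mu$.} For $T'<T$, let $S$ be the supremum of $\min\{t,T'-t\}\,\N(t)$ over $(0,T')$, which is finite. Choose $t_0$ at which this quantity exceeds $S/2$, and put $d=\frac14\min\{t_0,T'-t_0\}$. On $[t_0-2d,t_0+d]$ we have $\N\le4\N(t_0)$ and $\mu\le1/d$. By \eqref{Hint}, Lemma \ref{tangential} applies with $\Theta=C(\N(t_0)+1/d)$. It gives
\[
\N(t_0)\lesssim\big(\N(t_0)+1/d\big)^{1-c}+1/d .
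\]
Hence $\N(t_0)\lesssim1/d$, so that $S$ is bounded independently of $T'$. We let $T'\to T$.

\emph{Step 2. Lowering the exponent.} Lemma \ref{tangential} with $d=(T-t_0)/2$ now gives
\[
\|a\|_{C^{1/2}}\lesssim\mu,\qquad\|V\|_{C^{1+\beta}}\lesssim\mu^{1-c},\qquad\|a\|_{L^\infty}\lesssim\mu^{1-2c},
\]
the last by integration of $D_ta$. Since $\beta<1/8$,
\begin{equation}\label{abeta}
\|a\|_{C^\beta}\lesssim\|a\|_{L^\infty}^{3/4}\,\mu^{1/4}.
\end{equation}
Thus $\N\lesssim\mu^\kappa$ for some $\kappa\in[\kappa_0,1)$.

Given any such $\kappa$, Lemma \ref{normal} and \eqref{Hint} yield $\|V\|_{C^{1+\beta}}\lesssim\mu^{(1-c)\kappa}$. Proposition \ref{pressure} and \eqref{Dta} yield $|D_ta|\lesssim\mu^{2\kappa}$, and hence $\|a\|_{L^\infty}\lesssim\mu^{\max\{2\kappa-1,\,1/5\}}$. By \eqref{abeta}, we may replace $\kappa$ with
\[
\max\big\{\kappa_0,\ (1-c)\kappa,\ (3\kappa-1)/2\big\}.
\]
After finitely many steps $\kappa=\kappa_0<\frac12$. Then $|D_tu|\lesssim\mu^{2\kappa_0}$ on $\Sigma$. This is integrable in time, so $u$ is bounded on $\Sigma$, and hence in $\D$.
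\end{proof}

\section{Proof of the Main Theorem}\label{sec_proof}

The bound on $u$ is part of Theorem \ref{velocity}. We suppose that there is contact at time $T$ and derive a contradiction.

\subsection{The outermost sheet}
The velocity is bounded, and $|D_t\tau|\lesssim\mu^{1/2}$ is integrable. Sheets chosen at a time close to $T$ therefore remain graphs until time $T$, and they converge in $C^2$ by \eqref{slopes}. Contact means that at least two of the limiting sheets pass through one point, where they are tangent.

We place the origin at this point. For $t$ close to $T$, a small square $Q_{r_1}$ meets only sheets $f_1<\dots<f_N$, $N\ge2$, with $f_i(0,T)=f_i'(0,T)=0$. If the wall is one of them, we orient the coordinates so that it is $f_1$. Then $f_N$ belongs to $\Gamma$, and a layer of fixed thickness above it is filled by one fluid. The hypotheses are unchanged if we exchange the fluids and the sign of $H$, so we may assume that this fluid is $\Omega^+$.

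We first estimate $u^+$. By \eqref{ftt} and Theorem \ref{velocity}, the sheet $f=f_N$ satisfies
\[
\|f_t\|_{C^\beta}\lesssim\mu^{1/2},\qquad\|f_{tt}\|_{C^\beta}\lesssim\mu,\qquad\|f\|_{W^{4,\infty}}\lesssim\mu^2 .
\]
We use the splitting \eqref{split} for $\ve\le\mu^{-1/2}$, and the trivial splitting for larger $\ve$. Then \eqref{interp} gives $\|f_t\|_{C^{2+\beta/2}}\lesssim\mu^{3/2}$.

Above $f$, in a smaller square, the Schauder estimate gives $\|\nabla\Psi\|_{C^{1+\beta}}\lesssim\mu^{1/2}$. We flatten $f$, differentiate Laplace's equation in $x_1$, and apply the Schauder estimate once more. Since $\|f\|_{C^{3+\beta}}\lesssim\mu$, we obtain $|u^+_{ss}|\lesssim\mu^{3/2}$. After decreasing $r_1$, the quantities in \eqref{xi} thus satisfy
\begin{equation}\label{coeff}
|\xi|\lesssim1,\qquad|c_1|\lesssim\mu^{1/2},\qquad|\p_sc_0|+|\p_sc_1|\lesssim\mu^{3/2}\qquad\text{on }f_N .
\end{equation}
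Fix $t_1$ close to $T$. From now on, $I(t)$ is an arc of $f_N$ that is transported by $u^-$ and lies in $|x_1|\le r_1/4$ at time $t_1$. Since $u$ is bounded, it remains in $|x_1|\le r_1/2$.

\subsection{The fluid carried by an arc}
For $X\in I(t)$, let $Y$ be the nearest point of the sheet $f_{N-1}$. Put $h=|X-Y|$ and $\mathrm e=(X-Y)/h$. For small $r_1$, Lemma \ref{film} applies to the segment from $Y$ to $X$. By \eqref{slopes}, $\mathrm e$ makes an angle $O(\sqrt h)$ with the normal at $X$. Using \eqref{film1} and $\div u^-=0$, we find that along the trajectory of $X$,
\[
\frac{\dot h}h=\frac{\mathrm e\cdot(u^-(X)-u^-(Y))}h=n\cdot\nabla u^-(X)\,n+O(\N)=-\tau\cdot u^-_s(X)+O(\N).
\]
The rate of stretching of $ds$ is $\tau\cdot u^-_s$, and $\N$ is integrable in time. Therefore
\begin{equation}\label{mass}
\int_{I(t)}h\,ds\gtrsim\int_{I(t')}h\,ds\qquad\text{for }t_1\le t'\le t<T .
\end{equation}

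\subsection{The rate of stretching}
By \eqref{H2}, there are $0<\vartheta<m$ and $\Lambda<\vartheta(\vartheta+1)$ such that $\sigma H_{ss}\le\Lambda\rho^-\mu^2$ for $t\ge t_1$. From \eqref{xi}, \eqref{length2} and \eqref{coeff},
\begin{equation}\label{system}
\dot\ell=\frac{\delta\xi}{\rho^-}+O(\mu^{1/2})\,\ell,\qquad\frac d{dt}\delta\xi=\sigma\,\delta H_s+O(\mu^{1/2})\,\delta\xi+O(\mu^{3/2})\,\ell .
\end{equation}
Hence $z=\delta\xi/(\rho^-\mu\ell)$ satisfies
\begin{equation}\label{riccati}
\frac{dz}{d\log\mu}\le\Lambda-z-z^2+C\mu^{-1/2}(1+|z|).
\end{equation}
If $t_1$ is close enough to $T$, the right side is at most $-c(1+z^2)$ whenever $z\ge\vartheta$. So there is $t_2\in(t_1,T)$, independent of the arc, such that $z\le\vartheta$ on $[t_2,T)$. By \eqref{system}, on this interval
\begin{equation}\label{stretch}
\delta\xi\le\vartheta\rho^-\mu\,\ell,\qquad\ell(t)\lesssim\ell(t_2)\,\mu^\vartheta .
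\end{equation}

\subsection{The contradiction}
The flow of $u^-$ on $f_N$ extends continuously to time $T$. By the intermediate value theorem, some particle reaches the origin at that time. Let $\ve>0$ be small and put $r=\ve^{m/2}$, so that $\ve=r^\omega$.Choose $I$ to contain this particle and to have length $\ell(t_2)=r\ve^\vartheta$. At time $T-\ve$, \eqref{stretch} gives $\ell\lesssim r$ and $\delta\xi\le Cr/\ve$. Let $L=\sup_{[T-\ve,T)}\ell$. On this last interval we use the bound $|\delta H_s|\lesssim\mu L^{1-\omega}$ from \eqref{Hint}. Integrating the two equations \eqref{system} in turn, we obtain
\[
\delta\xi\le C\Big(\frac r\ve+L^{1-\omega}\log(\ve\mu)+L\mu^{1/2}\Big),\qquad L\lesssim r+r^\omega L^{1-\omega}+\ve^{1/2}L .
\]
Hence $L\lesssim r$.

At time $T$ we have $f_N-f_{N-1}\lesssim x_1^2$. Thus $h\lesssim r^2+o(1)$ on $I(t)$ as $t\to T$. At the fixed time $t_2$, the width $h$ has a positive lower bound. Now \eqref{mass} gives
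\[
r\ve^\vartheta\lesssim r^3=r\ve^m .
\]
Since $\vartheta<m$, this fails as $\ve\to0$. Theorem \ref{thm1} is proved.\qed

\section{The constant is attained}\label{sec_opt}

We now prove Theorem \ref{thm2}. We may assume that $\rho^-\le\rho^+$. The fluid $\Omega^+$ will be a drop close to the unit disc, which touches itself across the line $x_1=\pm1$ of the channel. The equations are reversible, so we construct a solution for $0<t\le t_0$ with contact at $t=0$.

\subsection{An equation on the circle}
Let $(r,\theta)$ be polar coordinates in $\mathcal Q=(-1,1)\times(-2,2)$, and let $y=(r^2-1)/2$, so that $dx=dy\,d\theta$. We seek $\Gamma$ in the form
\[
y=\eta(\theta,t),\qquad\eta=w'-e .
\]
Here $w$ is odd and $\pi$-periodic, and primes are derivatives in $\theta$. The small constant $e>0$ keeps the gap open and will be sent to zero. \emph{All constants are independent of $e$.} Unless a function is said to be even, $H^k$ is the space of odd $\pi$-periodic functions.

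Given an odd $\pi$-periodic $\psi$, let $\Psi$ be harmonic in $\mathcal Q\setminus\Gamma$, equal to $\psi$ on $\Gamma$, and zero on $\p\mathcal Q$. It is odd in $x_1$ and in $x_2$. Hence $u=(\p_2\Psi,-\p_1\Psi)$ extends to the channel and has a single-valued potential in each fluid. The kinematic condition is $\psi=\dot w$. Define
\[
\M(\psi,\psi)=\int_{\mathcal Q}\rho|\nabla\Psi|^2,\qquad\mathscr L(w,\psi)=\tfrac12\M(\psi,\psi)-\sigma|\Gamma| .
\]
Let $X(\theta)$ parametrize $\Gamma$, and let $X_y$ be the coordinate vector of $y$. On $\Gamma$ we have $u=\psi'X_y-\Psi_yX'$ and $u\cdot\tau=-\p_n\Psi$. By Hadamard's formula, the derivative of $\frac12\M(\psi,\psi)$ with respect to $\eta$ is
\[
Q=\big[\rho\big(\tfrac12|u|^2-\Psi_y\,\p_n\Psi\,|X'|\big)\big]=\big[\rho\big(\psi'X_y\cdot u-\tfrac12|u|^2\big)\big].
\]
Therefore
\[
\pp:=\p_\psi\mathscr L=\M\psi=-[\rho u]\cdot X',\qquad\qq:=-\p_w\mathscr L=(Q-\sigma H)'.
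\]
If the pressures are defined by Bernoulli's law, then $[p]'=\p_t\pp+Q'$. So \eqref{euler} reduces to
\begin{equation}\label{EL}
\R(w):=\p_t\pp(w,\dot w)+\qq(w,\dot w)=0 .
\end{equation}
At $w=\psi=0$ we have $\p_w\qq=A_e:=\sigma(1-2e)^{-3/2}(\p_\theta^4+\p_\theta^2)$, which is coercive on $H^2$.

\subsection{Estimates in the gap}
For small $\epsilon>0$, let $\varrho^2=\sin^2\theta+2\epsilon\cos^2\theta$ and $\mathcal U=\mathcal Q\cap\{y>-\epsilon\}$. The radial sections of $\mathcal U$ have length comparable to $\varrho^2$. For a function of $\theta$, or a function on $\mathcal U\cap\{r<7/4\}$, set
\[
|F|_{l,\gamma}=\sup_x\varrho(x)^{-\gamma}\big\|F(x+c\varrho(x)^2\,\cdot)\big\|_{C^{l+1/4}} .
\]
Here $c$ is small, and the H\"older norm is taken on the part of the unit ball where the function is defined. The exponents $\gamma$ add under multiplication, and a derivative lowers $\gamma$ by $2$. We also use the $\epsilon$-dependent norms
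\[
\|v\|_Z=\|v\|_{H^3}+|v'|_{1,2},\qquad\|v\|_{Z'}=\|v\|_{H^2}+|v|_{1,23/8},\qquad\|v\|_{\mathcal H}^2=\M(v,v)\big|_{\eta=-\epsilon}.
\]
For odd $v$ and even $\zeta$, the Sobolev and Hardy inequalities give
\begin{equation}\label{elem}
\begin{gathered}
|v|_{1,1}\lesssim\|v\|_{H^2},\qquad|\zeta|_{1,0}\lesssim\|\zeta\|_{H^2},\qquad|v|_{1,3}+\|v\|_{Z'}\lesssim\|v\|_Z,\\
|\zeta|_{1,2}\lesssim\epsilon^{-1}|\zeta(0)|+\epsilon^{-1/4}\|\zeta\|_{H^2},\qquad\|v\|_{Z'}\lesssim\epsilon^{-15/16}\|v\|_{H^2},\\
\|v\|_{\mathcal H}\lesssim\|v\|_{H^1},\qquad\|v\|_{H^{-1}}\lesssim\|\varrho v\|_{L^2},\qquad\|v\|_Z\lesssim\|v\|_{W^{3,\infty}}\ \text{ if }v'(0)=0 .
\end{gathered}
\end{equation}
We call $w$ \emph{$\epsilon$-admissible} if $e+\epsilon+\|w\|_{H^3}+|\eta+\epsilon|_{1,2}\le\ve_0$, where $\ve_0$ is a fixed small number.

Let $\phi=(1-x_1^2)\chi_0(r)$, where the cut-off $\chi_0$ is $1$ for $r\le5/4$ and $0$ for $r\ge3/2$. The function $\chi=\phi/\varrho^2$ equals $1$ on $y=-\epsilon$. For admissible $w$, the map $\Phi:y\mapsto y+\chi\,(\eta+\epsilon)$ sends $\mathcal U$ onto $\Omega^-\cap\mathcal Q$. It turns the Laplacian into $\div(\A\nabla\cdot)$, with $\A$ symmetric and $|\A-\mathrm{Id}|_{0,0}\lesssim\ve_0$.

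\begin{lemma}\label{weighted}
Let $l\in\{0,1,2\}$, $\gamma\in\mathbb R$, and $|\A|_{l,0}\lesssim1$. Let $F$ and $f$ be supported in $r\le3/2$, with $f=0$ if $l=0$. Uniformly in $\epsilon$, the solution $\varphi\in H^1_0(\mathcal U)$ of $\div(\A\nabla\varphi)=\div F+f$ satisfies
\[
|\nabla\varphi|_{l,\gamma}\lesssim|F|_{l,\gamma}+|f|_{l-1,\gamma-2}.
\]
\end{lemma}

\begin{proof}
Normalize the right side to $1$. Let $\mathsf d(\theta)$ be the distance to a given $\theta_0$ in the metric $d\theta/\varrho^2$. Since $|(1/\varrho)'|\lesssim\varrho^{-2}$, both $\varrho(\theta)/\varrho(\theta_0)$ and its reciprocal are $O(1+\mathsf d)$. Following Agmon's method, we test the equation with $\exp(-c\mathsf d)\varphi$, for small $c$, and use Poincar\'e's inequality on the radial sections. This gives
\[
\int_{\mathcal U}\exp(-c\mathsf d)\big(|\nabla\varphi|^2+\varrho^{-4}\varphi^2\big)\lesssim\int\exp(-c\mathsf d)\varrho^{2\gamma+4}\frac{d\theta}{\varrho^2}\lesssim\varrho(\theta_0)^{2\gamma+4}.
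\]
The Schauder estimates at scale $\varrho(\theta_0)^2$ complete the proof.
\end{proof}

\begin{lemma}\label{multi}
The following bounds are uniform over $\epsilon$-admissible $w$.

{\rm(a)} With $\gamma=\sum_{i=0}^j(\gamma_i-2)$, the trace of $u^-$ satisfies
\[
|\p_\eta^ju^-[\zeta_1,\dots,\zeta_j]|_{0,\gamma}\lesssim|\psi|_{1,\gamma_0}\prod_{i\ge1}|\zeta_i|_{1,\gamma_i}.
\]
The trace of $u^+$ satisfies the same bound in unweighted H\"older norms.

{\rm(b)} Regard any $w$-derivative of $H'$, $\M\psi$ or $Q'$ as a multilinear function of the directions and of $\psi$. Its $H^{-1}$ norm is bounded by the product of the $Z$ norms of its arguments. One of these norms may be replaced by the $H^3$ norm, and two may be so replaced at the cost of a factor $\epsilon^{-3/4}$.

{\rm(c)} Let $\|\psi\|_{Z'}\le\ve_0$. Each derivative of $\mathscr L$ is bounded when two directions are measured in $H^2\times\mathcal H$ and the others in $Z\times Z'$. Each derivative of $\qq$ is bounded in $H^{-1}$ when one direction is measured in $H^3\times H^2$ and the others in $Z\times Z'$. Moreover, $\p_w\qq=A_0+O(\ve_0)$, both from $H^2$ to $H^{-2}$ and from $H^3$ to $H^{-1}$.
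\end{lemma}

\begin{proof}
The length and the curvature are explicit smooth functions of $\eta$ and its derivatives, for which the bounds are immediate. The drop is treated as below, with $\varrho$ replaced by $1$. We therefore consider only $\Omega^-$.

(a) Let $\T:F\mapsto\nabla\varphi$ be the operator of Lemma \ref{weighted}, which is also symmetric and bounded on $L^2$. Then $G:=\nabla(\Psi\circ\Phi)=(\mathrm{Id}-\T\A)\nabla(\chi\psi)$. A variation $\dot\A$ produces the variations $\dot\T=-\T\dot\A\T$ and $\dot G=-\T\dot\A G$. A derivative of $\A$ or of $\nabla\Phi$ in the directions $\zeta_i$ is bounded pointwise by $\prod(\varrho^{-2}|\zeta_i|+|\zeta_i'|)$, and in the norm $|\cdot|_{0,\sum_{i\ge1}(\gamma_i-2)}$ by $\prod|\zeta_i|_{1,\gamma_i}$. Now apply Lemma \ref{weighted}.

(b) If all arguments are measured in $Z$, then by (a) the $\M$-terms are $O(\varrho)$ and the $Q$-terms are $O(\varrho^2)$. By \eqref{elem}, each argument measured in $H^3$ costs a factor $\varrho^{-2}$. We conclude from \eqref{elem} and $\|\varrho^{-2}\|_{L^2}\lesssim\epsilon^{-3/4}$.

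(c) A $w$-derivative of $\M(\psi_1,\psi_2)$ is a sum of integrals $\int G_2\cdot\A_1\T\A_2\cdots\T\A_kG_1$, where the $\A_i$ are derivatives of $\A$. If $\psi_i$ is one of the two distinguished directions, we estimate $G_i$ in $L^2$. Otherwise we start from $G_i$ and apply the factors in the norm $|\cdot|_{0,7/8}$, until we meet a distinguished direction $\zeta$. There we use
\[
\int_{\mathcal U}\big(\varrho^{-2}|\zeta|+|\zeta'|\big)^2\varrho^{7/4}\lesssim\int\big(\varrho^{-1/4}\zeta^2+\zeta'^2\big)\,d\theta\lesssim\|\zeta\|_{H^1}^2 .
\]
The remaining factors are bounded on $L^2$, and the Cauchy--Schwarz inequality gives the first assertion. For the second, (a) bounds the derivatives of $Q$ by $\varrho^{-1/4}\in L^2$. The last assertion holds because $Q$ is quadratic in $\psi$.
\end{proof}

\subsection{Solutions that vanish at $t=0$}
We write $v=O_k(t^n)$ in a given space if $v$ is $C^k$ on $(0,t_0]$ and $\|\p_t^jv\|\lesssim t^{n-j}$ for $j\le k$.

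\begin{proposition}\label{solve}
For $K\ge5$ there is $C_K$, depending only on $K,\rho^\pm,\sigma$, with the following property. Let $\bar w\in C^{K+3}((0,t_0];H^3)$. Suppose that $\bar U=(\bar w,\p_t\bar w)$ satisfies the hypotheses of Lemma \ref{multi}{\rm(c)} with $\ve_0/2$ and a continuous $\epsilon(t)$, and that
\[
\|\p_t^j\bar U\|_{Z\times Z'}\le(\lambda/t)^j,\qquad1\le j\le K+1 .
\]
Let $f=O_{K+1}(t^n)$ in $H^{-1}$, with $n\ge K+1+C_K\lambda$. Then $\R'(\bar w)v=f$ has a solution with
\[
v=O_{K-2}(t^n)\ \text{ in }H^2,\qquad v=O_{K-2}(t^{n-1})\ \text{ in }H^3 .
\]
If $\epsilon(t)\ge t^{n-2}$, the same holds for $\R(\bar w+v)-\R(\bar w)=f$, after decreasing $t_0$.
\end{proposition}

\begin{proof}
We treat the nonlinear equation. The linear one is handled in the same way, without the continuity argument. Project the equation onto finitely many Fourier modes, and multiply $f$ by a cut-off $\chi_1(t/t_1)$ that vanishes near $t=0$. We obtain an ordinary differential equation, with a solution $v$ that vanishes for small $t$. Put
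\[
v_k=\p_t^kv,\qquad Y_k=(v_k,v_{k+1}),\qquad N_k=\|Y_k\|_{H^2\times\mathcal H}.
\]
We estimate $v$ as long as
\begin{equation}\label{boot}
\|Y_j\|_{Z\times Z'}\le\tfrac12\ve_0(\lambda/t)^j,\qquad j\le K-2 .
\end{equation}

\emph{Step 1. The energy estimate.} With $U=\bar U+Y_0$, define $(g_k,\tilde g_k)$ by
\[
\p_t^k\big\{(\pp,\qq)(U)-(\pp,\qq)(\bar U)\big\}=D(\pp,\qq)(U)Y_k+(g_k,\tilde g_k).
\]
Each term of $\p_t(g_k,\tilde g_k)$ contains a factor $Y_j$ with $j\le k$, possibly after use of the mean value theorem. We measure the factor of highest order in $H^2\times\mathcal H$. The other factors $Y_j$ have $j\le(K+1)/2\le K-2$. By Lemma \ref{multi}(c) and \eqref{boot}, for $k\le K$,
\[
\|\p_tg_k\|_{\mathcal H^*}+\|\p_t\tilde g_k\|_{H^{-2}}\lesssim B_k:=\sum_{j\le k}(\lambda/t)^{k+1-j}N_j .
\]
Let $A=-\p_w^2\mathscr L(U)$ and $b=\p_w\p_\psi\mathscr L(U)$. With $z=v_k$ and $F=\tilde g_k-\p_t^kf$, the differentiated equation reads
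\[
\tfrac d{dt}\big\{\M(\dot z,\varphi)+b(z,\varphi)+\langle g_k,\varphi\rangle\big\}+A(z,\varphi)-b(\varphi,\dot z)+\langle F,\varphi\rangle=0 .
\]
We expand the derivative and take $\varphi=\dot z$. The two terms $b(\dot z,\dot z)$ cancel, and we obtain
\[
\tfrac d{dt}\big\{\tfrac12\M(\dot z,\dot z)+\tfrac12A(z,z)+\langle F,z\rangle\big\}=\tfrac12\dot A(z,z)-\tfrac12\dot\M(\dot z,\dot z)-\dot b(z,\dot z)-\langle\dot g_k,\dot z\rangle+\langle\dot F,z\rangle .
\]
The form $A$ is coercive, the forms $\dot A,\dot\M,\dot b$ are $O(\lambda/t)$, and $F=\int_0^t\dot F$. Therefore
\[
N_k(t)\le C\int_0^t\big(B_k+\|\p_t^{k+1}f\|_{H^{-2}}\big),
\]
where $C$ depends only on $K,\rho^\pm,\sigma$. Let $B$ be the supremum of $t^{-n}(t/\lambda)^kN_k$ over $t$ and $k\le K$. Then $B\le C(K+1)\lambda B/(n-K)+O(1)$. For $C_K\ge2C(K+1)$, we conclude that $N_k\lesssim t^{n-k}$.

\emph{Step 2. The $H^3$ estimate.} By \eqref{elem}, $\mathcal H^*\subset H^{-1}$. The Fourier projection commutes with $A_0$. For $j\le K-1$, the equation and Lemma \ref{multi}(c) thus give
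\[
\|A_0v_j\|_{H^{-1}}\le C\ve_0\|v_j\|_{H^3}+O\Big(t^{n-1-j}+\sum_{i<j}t^{i-j}\|v_i\|_{H^3}\Big),
\]
with $C$ independent of $j$. By induction, $\|v_j\|_{H^3}\lesssim t^{n-1-j}$. By \eqref{elem}, $\|Y_j\|_{Z\times Z'}\lesssim\epsilon^{-1}t^{n-1-j}\le t^{1-j}$, which improves \eqref{boot} when $t_0$ is small.

The maps $\pp,\qq$ are smooth from $C^{2+1/4}\times C^{1+1/4}$ to $H^{-2}$, and $H^3$ is compactly embedded in $C^{2+1/4}$. We may therefore remove the projection and the cut-off by the Arzel\`a--Ascoli theorem.
\end{proof}

\subsection{The Taylor polynomial at the time of contact}

\begin{lemma}\label{taylor}
Let $m=2M\ge8$. For all small $\delta,e>0$ there are $w_0,\dots,w_{M-2}\in W^{3,\infty}$ and $w_{M-1},w_M,w_{M+1}\in H^3$, of norm at most $C(m)\delta$, such that
\[
w_j'(0)=0\quad(j<M),\qquad w_M'(0)=-m!\,\delta,
\]
and $\R\big(\sum_jt^{2j}w_j/(2j)!\big)$ vanishes to order $m+2$ at $t=0$.
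\end{lemma}

\begin{proof}
We build the conditions $w_j'(0)=0$, $j<M$, into the spaces, and take $\epsilon=e$. The residual is even in $t$. Let $\mathcal F_j$, $0\le j\le M$, be its derivative of order $2j$ at $t=0$. This is a sum of the multilinear expressions of Lemma \ref{multi}(b), evaluated at $w_0$, whose arguments $w_i$ have $\sum i\le j+1$. At most one argument has $i\ge M-1$.

If $j\le M-2$, the only term with such an argument is $\M w_{M-1}$. By Lemma \ref{multi}(a),
\begin{equation}\label{Minf}
\|\M v\|_{L^\infty}\lesssim|v|_{1,2}+\|v\|_{H^2}\lesssim\|v\|_{H^3}\qquad\text{if }v'(0)=0,
\end{equation}
and the same holds for the derivatives of $\M$ in $w_0$. Hence $\mathcal F_j$ is smooth near $0$, uniformly in $e$, with values in $\p_\theta L^\infty$ for $j\le M-2$ and in $H^{-1}$ otherwise.

We have $\mathcal F(0)=0$. By the contraction principle, it suffices to find a uniformly bounded right inverse for the derivative of $(\mathcal F,w_M'(0))$ at $0$. That is, we must solve
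\[
A_ew_j+\M_ew_{j+1}=f_j\qquad(0\le j\le M),
\]
with prescribed values $w_j'(0)$, where $\M_e=\M|_{\eta=-e}$.

Let $S_e=-A_e^{-1}\M_e:H^2\to H^3$. Lemma \ref{multi}(a) and \eqref{elem} give $\|\p_eS_e\|\lesssim e^{-3/4}$, so $S_e$ converges in norm to some $S$. The operator $S$ is symmetric for the inner product $\langle A_0\cdot,\cdot\rangle$. It is injective, because the energy of the drop bounds $\M_e$ from below.

We claim that the functionals $v\mapsto(S^iv)'(0)$, $i\ge1$, are linearly independent. Let $v_*\in H^2$ represent $v\mapsto v'(0)$ in this inner product. A nontrivial relation among the $S^iv_*$ would imply, by injectivity, that $v_*\in S(H^2)\subset H^3$. Then $v\mapsto v'(0)$ would be bounded on $H^1$, which is false.

Now $w_j=S_e^{M+1-j}w_{M+1}$ plus a bounded linear function of $f$. By the claim, for small $e$ we can prescribe all the $w_j'(0)$ by choosing $w_{M+1}$ in a fixed subspace of $H^3$ of dimension $M+1$. Finally, \eqref{Minf} and the equation bound $w_j$ in $W^{3,\infty}$ for $j\le M-2$.
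\end{proof}

\subsection{The exact solution}
Let $m$ be large and even, and fix a small $\delta$. Write the polynomial of Lemma \ref{taylor} as $W+v^0$, where $W$ consists of the terms with $j\le M-2$. We call $v$ a \emph{$k$-profile} if
\[
v=O_k(t^{m-2})\ \text{ in }H^3,\qquad v'(0,t)=-\delta t^m+O_k(t^{m+1}).
\]
Thus $v^0$ is an $m$-profile. Let $v$ be a $k$-profile, let $0\le s\le1$, and put $\epsilon=e+s\delta t^m$. By \eqref{elem}, for small $t$ the pair $U=(W+sv,\dot W+s\dot v)$ satisfies the hypotheses of Lemma \ref{multi}(c) with $\ve_0/2$, and
\begin{equation}\label{rate}
\|\p_t^j(W+sv)\|_Z\le(C_*m/t)^j\quad(j\le k),\qquad\|\p_t^jU\|_{Z\times Z'}\le(C_*m/t)^j\quad(j<k)
\end{equation}
for $j\ge1$. The constant $C_*$ does not depend on $m$, since only $\p_t^j(\delta t^m)$ contributes at the order $t^{-j}$.

Suppose that $z=O_k(t^n)$ in $H^3$. Each term of $\R$ contains at most two time derivatives, and $\epsilon^{-3/4}\lesssim s^{-3/4}t^{-3m/4}$. So Lemma \ref{multi}(b) gives
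\begin{equation}\label{gain}
\R''(W+sv)[v,z]=s^{-3/4}\,O_{k-2}\big(t^{n+m/4-4}\big)\qquad\text{in }H^{-1}.
\end{equation}
In particular, $\R(W+v^0)=\R(W)+\R'(W)v^0+O_{m-2}(t^{5m/4-6})$. By Lemma \ref{multi}(b) with $\epsilon=e$, all time derivatives of $\R(W)+\R'(W)v^0$ are bounded. By Lemma \ref{taylor} and the preceding identity, this sum vanishes to order $m+2$. Hence $\R(W+v^0)=O_{m-2}(t^{m+2})$.

We improve the approximation by inverting $\R'(W)$. The time derivatives of $W$ are bounded in $Z$. After decreasing $t_0$, Proposition \ref{solve} therefore applies to $\bar w=W$ with $\epsilon=e$ and with $\lambda$ as small as we please.

Suppose that $v$ is a $k$-profile, $8\le k\le m$, and that $\R(W+v)=O_{k-2}(t^n)$ with $n\ge m+2$. We solve $\R'(W)z=-\R(W+v)$ with $K=k-3$. Then $v+z$ is a $(k-5)$-profile, and by \eqref{gain},
\[
\R(W+v+z)=\int_0^1\!\!\int_0^1\R''\big(W+s(v+\tilde sz)\big)[v+\tilde sz,z]\,ds\,d\tilde s=O_{k-7}\big(t^{n+m/4-5}\big).
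\]
After $\lfloor m/10\rfloor$ steps we have $k\ge m/2$ and $n\ge m^2/50$.

Now take $K=15$ and $\lambda=C_*m$. For large $m$ we have $m^2/50\ge K+1+C_K\lambda$. By \eqref{rate}, the nonlinear part of Proposition \ref{solve} applies to $\bar w=W+v$. It yields a $13$-profile $v$ with $\R(W+v)=0$.

All bounds are independent of $e$. Letting $e\to0$ along a subsequence, we obtain a solution $w=W+v$ of \eqref{EL} with $e=0$, where $v$ is a $12$-profile. It is admissible with $\epsilon=\delta t^m$, so $\Gamma(t)$ is embedded for $t>0$. Since $\eta(0,t)\to0$, the points $\theta=0$ and $\theta=\pi$ meet in $\D$ at $t=0$.

\subsection{The curvature of the solution}
Write $F\in\mathcal S_l^\gamma$ if $|\p_t^jF|_{l,\gamma-j\omega}\lesssim1$ for all $j$ under consideration. We start with $j\le12$ and lose two time derivatives at each of the three stages below. The parameter $\epsilon$ is frozen when we differentiate in $t$. Unweighted bounds are also understood to include these time derivatives. Note that $\|F\|_{C^{1/4}}\lesssim|F|_{0,1/2}$.

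\emph{Step 1. Regularity.} Since $t\lesssim\varrho^\omega$, the definition of a profile gives $\eta+\epsilon\in\mathcal S_1^2$ and $\psi=\dot w\in\mathcal S_1^{3-\omega}$. We claim that, if $l\le2$ and $\eta$ is bounded in $C^{l+5/4}$, then
\begin{equation}\label{utrace}
\p_\theta^i(u^-\circ X)\in\mathcal S_{l-i}^{1-\omega-i}\qquad(0\le i\le l).
\end{equation}
For $l=0$ this is Lemma \ref{multi}(a). For $l=1,2$, put
\[
h=\phi\circ X=1-(1+2\eta)\cos^2\theta,\qquad\upsilon=\psi/h .
\]
The functions $h'$ and $\psi''$ are odd and Lipschitz, and hence $O(\varrho)$. It follows that $\p_\theta^i\upsilon\in\mathcal S_{l+1-i}^{1-\omega-i}$ for $i\le2$. The function $\tilde\Psi=\Psi-\upsilon\phi$ vanishes on the boundary of $\Omega^-\cap\mathcal Q$. After composition with $\Phi$,
\begin{equation}\label{tildePsi}
-\Delta\tilde\Psi=\upsilon\Delta\phi+r^{-2}(2\upsilon'\phi_\theta+\upsilon''\phi)\in\mathcal S_{l-1}^{1-\omega}.
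\end{equation}
We apply Lemma \ref{weighted} to this equation and to its time derivatives, and obtain $\nabla\tilde\Psi\in\mathcal S_l^{3-\omega}$. On $\Gamma$,
\begin{equation}\label{decomp}
\nabla\Psi=\upsilon\nabla\phi+h\upsilon'\nabla\theta+\nabla\tilde\Psi ,
\end{equation}
and \eqref{utrace} follows. Under the same assumption, $u^+$ is bounded in $C^{l+1/4}$.

Now we use $\sigma H'=\p_t\pp+Q'$. For $l=0,1$, it shows that $H$ is bounded in $C^{l+1/4}$, which is the assumption needed for $l+1$. For $l=2$ it gives
\begin{equation}\label{H2bound}
|H''|\lesssim\varrho^{-2\omega}\le|\sin\theta|^{-4/m}.
\end{equation}
Hence $H$ is bounded in $C^{2-4/m}$. For $t>0$, Schauder theory gives the regularity required in Definition \ref{def_sol}.

\emph{Step 2. The constant.} By \eqref{H2bound}, $t^2|H''|\lesssim L^{-2\omega}$ where $|\sin\theta|\ge Lt^{m/2}$. It therefore suffices to find the limit of $t^2H''$ in the region $|\theta|\le Lt^{m/2}$, for fixed $L$. There $\varrho^\omega$ is comparable to $t$.

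Since $\eta$ and $\dot\eta$ are bounded in $C^3$, we have $|\upsilon'''|\lesssim\varrho^{-2-\omega}$. Consider any sequence of points of $\Gamma$ in this region with $t\to0$. Rescale space about them by $\varrho^2$, and $\tilde\Psi$ by $\varrho^{5-\omega}$. Along a subsequence, the domains converge to a straight strip, the right sides of \eqref{tildePsi} converge to a function of the transverse variable, and the solutions converge locally in $C^3$. The limit is the unique bounded solution of the Dirichlet problem, so it also depends only on the transverse variable. Hence
\[
(\nabla\tilde\Psi\circ X)''=o(\varrho^{-1-\omega}).
\]
It follows that only the first term of \eqref{decomp} contributes to $H''$ at the order $t^{-2}$. Since $\nabla\phi\to(-2,0)$, we obtain, with $\bar u=2\upsilon$,
\begin{equation}\label{jet}
\sigma H''=\rho^-(\bar u_t+\bar u\bar u')'+o(t^{-2}).
\end{equation}

Let $k=\frac12h''(0,0)>0$, and rescale $t$ by $\ve$, $\theta$ by $\ve^{m/2}$, and $h$ by $\ve^m$. By Step 1 and the definition of a profile, as $\ve\to0$ the function $h$ converges to $2\delta t^m+k\theta^2$, with two derivatives in each variable. Since $(h\bar u)'=-h_t/\cos^2\theta$, the rescaled $\bar u$ converges to
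\[
-\frac{m\theta z}t,\qquad\text{where }z=\frac{2\delta t^m}{2\delta t^m+k\theta^2}\in(0,1].
\]
For this limit, $\bar u_t+\bar u\bar u'=t^{-2}\theta\{mz+m^2(2z^3-z)\}$ and $\theta z'=-2z(1-z)$. As $|X'|\to1$ and $H'$ is bounded, \eqref{jet} becomes
\[
\frac\sigma{\rho^-}\,t^2H_{ss}=m\,z(2z-1)+m^2\big\{z-2z^2(1-z)(1+6z)\big\}+o(1).
\]
Both polynomials in $z$ equal $1$ at $z=1$, and both take values in $[-1,1]$ on $[0,1]$. For the lower bound on the second, use $z^2(1-z)\le\frac4{27}$ when $z\le\frac9{10}$, and $z^2(1-z)\le\frac1{10}$ otherwise. Therefore
\[
\lim_{t\to0}t^2\|H_{ss}\|_{L^\infty}=m(m+1)\rho^-/\sigma .
\]
Reversing time, with $T=t_0$, completes the proof of Theorem \ref{thm2}.\qed

\end{document}
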